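\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ricci}{Ricci}
\DeclareMathOperator{\MCV}{MCV}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

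\title{Width and Ricci curvature in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g_0)$ be a closed $n$-manifold with $\Ricci\geq-(n-1)$ and volume $V_0$, and let $g$ be a conformal metric of volume $V$. For each $1\leq k\leq n-1$ we construct a map from $(M,g)$ to $\R^{n-k}$ all of whose fibers have volume at most $C(n)\max\{1,V_0\}^{\frac{n-k}{n}}V^{\frac kn}$. We also prove the corresponding bound for the whole volume spectrum of $k$-cycles.

The estimate for maps is optimal for all $n$ and $k$: we exhibit a closed $n$-manifold with arbitrarily large finite covers on which every piecewise linear map to $\R^{n-k}$ has a fiber whose volume is at least a fixed multiple of the total volume.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

Glynn-Adey and Liokumovich \cite{GL} proved that a closed Riemannian $n$-manifold $M$ can be swept out by hypersurfaces of volume at most
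\[C(n)\max\{1,\MCV(M)\}^{\frac1n}\Vol(M)^{\frac{n-1}{n}}.\]
Here $\MCV(M)$ is Hassannezhad's min-conformal volume \cite{Has}, the infimal volume of a metric in the conformal class of $M$ with $\Ricci\geq-(n-1)$. We extend this inequality to cycles of every dimension, and the cycles we obtain are the fibers of a map. All manifolds are connected.

\begin{definition}
For $1\leq k\leq n-1$ the \emph{$k$-width}, or waist, of $M$ is
\[\W_k(M)=\inf_F\sup_{y}\Vol_k(F^{-1}(y)).\]
Here $\Vol_k$ is Hausdorff measure and $F:M\to\R^{n-k}$ ranges over piecewise linear (PL) maps, that is, maps which are affine on the simplices of some smooth triangulation.
\end{definition}

\begin{theorem}\label{main}
For every closed Riemannian $n$-manifold $M$ and every $1\leq k\leq n-1$,
\[\W_k(M)\leq C(n)\max\{1,\MCV(M)\}^{\frac{n-k}{n}}\Vol(M)^{\frac kn}.\]
\end{theorem}

The fibers of such a map form a sweep-out, so the case $k=n-1$ contains the theorem of \cite{GL}. By Almgren's min-max theorem \cite{Alm65,Pitts}, a sweep-out by $k$-cycles of mass at most $W$ yields a non-zero stationary integral $k$-varifold of mass at most $W$. Theorem \ref{main} therefore also bounds the least mass of such a varifold. In particular we have the following.

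\begin{corollary}
If $\Ricci(M)\geq-(n-1)a^2$ with $a\geq0$, then for every $1\leq k\leq n-1$
\[\W_k(M)\leq C(n)\max\{\Vol(M)^{\frac kn},\ a^{n-k}\Vol(M)\},\]
and $M$ contains a non-zero stationary integral $k$-varifold whose mass satisfies the same bound.
\end{corollary}

The construction also controls the volume spectrum $\omega^k_p(M)$ of mod $2$ $k$-cycles, whose definition is recalled in Section \ref{sec:width}.

\begin{theorem}\label{spectrum}
For every closed Riemannian $n$-manifold $M$, every $1\leq k\leq n-1$ and every $p\geq1$,
\[\omega^k_p(M)\leq C(n)\max\{p,\MCV(M)\}^{\frac{n-k}{n}}\Vol(M)^{\frac kn}.\]
\end{theorem}

The growth in $p$ agrees with the Weyl law \cite{LMN,Wu}. Our last result shows that the power of $\MCV$ in Theorem \ref{main} cannot be lowered for any pair $(n,k)$.

\begin{theorem}\label{sharp}
For all $1\leq k\leq n-1$ there are a closed Riemannian $n$-manifold $M$, a constant $c>0$ and finite covers $M_i\to M$ with $\Vol(M_i)\to\infty$ such that
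\[\W_k(M_i)\geq c\Vol(M_i).\]
If $k\geq n/2$, they can be chosen so that also $\omega_1^k(M_i)\geq c\Vol(M_i)$.
\end{theorem}

Indeed, scale $M$ so that $\Ricci\geq-(n-1)$. Then $\MCV(M_i)\leq\Vol(M_i)$, and both sides of the inequality in Theorem \ref{main} are comparable to $\Vol(M_i)$. For $k<n/2$ we do not know whether the power of $\MCV$ is also optimal for the mod $2$ widths of Theorem \ref{spectrum}.

\subsection{Previous work}

For hypersurfaces, Sabourau \cite{Sab} treated the case $\Ricci\geq0$ independently of \cite{GL}, and Wang \cite{Wang} proved the case $k=n-1$ of Theorem \ref{spectrum}. These results are non-linear counterparts of the eigenvalue bounds of Korevaar \cite{Kor} and Hassannezhad \cite{Has}.

In higher codimension, Guth proved the width-volume inequality for open subsets of $\R^n$ \cite{Guth07} and found the order of growth of $\omega_p^k$ for the Euclidean ball \cite{Guth09}. Liokumovich and Zhou \cite{LZ} used min-max surfaces to prove $\W_1(M)\leq C\Vol(M)^{1/3}$ for $3$-manifolds of positive Ricci curvature. We know of no earlier bound for $n\geq4$ and $k\leq n-2$ that depends only on the volume and a lower Ricci bound. The Weyl law, recently established for all $k$ by Wu \cite{Wu}, describes $\omega_p^k(M)$ as $p\to\infty$ with $M$ fixed, whereas Theorem \ref{spectrum} is uniform in $p$ and $M$.

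Families with width proportional to volume are called topological expanders, following Gromov \cite{Gro10}. Simplicial examples of bounded degree were found in all dimensions by Evra and Kaufman \cite{EK}. Riemannian examples were given by Bader and Sauer \cite{BS} in codimension two, and by Fr\k{a}czyk and Lowe \cite{FL} for locally symmetric spaces, in codimensions that are small compared with the dimension. Zung \cite{Zung} constructed $3$-manifolds of bounded geometry with $\W_1\geq c_\epsilon\Vol^{1-\epsilon}$. The main point of Theorem \ref{sharp} is the linear bound for $k<n/2$, where the usual thickening of an expander complex is not available.

Several ideas below are borrowed. Repeated subdivision starting from the smallest ball of given mass comes from \cite{Kor,GL}. Taking a minimal cut, comparing it with small spheres, and then cutting the cut is the method of Papasoglu \cite{Pap}. The counting arguments in Lemmas \ref{initial} and \ref{cover} are of the kind used by Cwikel \cite{Cwi} and by Har-Peled and Mendel \cite{HM}, respectively. Section \ref{sec:spectrum} uses Guth's bending into a skeleton \cite{Guth07,Guth09}, and Section \ref{sec:sharp} ends with Gromov's overlap argument \cite{Gro10,DKW}.

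\subsection{Plan of the Paper}

We build the map one coordinate at a time. The level sets of the first coordinate carry no curvature bound, so the codimension one theorem cannot be applied to them again. We replace the curvature bound by a bound on a multiscale norm of a measure, which minimal cuts do inherit.

Section \ref{sec:width} contains the definitions. In Section \ref{sec:iso} we introduce the norm and estimate a single cut. In Section \ref{sec:small} we sweep out small subsets and arrange them in a suitable order. In Section \ref{sec:proof} we combine the functions constructed on different fibers by taking a maximum, and prove Theorem \ref{main}. Theorems \ref{spectrum} and \ref{sharp} are proved in Sections \ref{sec:spectrum} and \ref{sec:sharp}.

\section{Width of Riemannian manifolds}\label{sec:width}

Throughout, $q=n-k$. Let $Z_k(M)$ be the component of $0$ in the space of mod $2$ $k$-cycles with the flat topology. Almgren's construction \cite{Alm62} assigns an element of $H_n(M;\Z_2)=\Z_2$ to each $q$-cycle in $Z_k(M)$. One triangulates the $q$-cycle finely, assigns to each vertex its $k$-cycle, assigns inductively to each $j$-simplex a $(k+j)$-chain of small mass filling the chains of its faces, and sums over the $q$-simplices. This defines a class $\lambda\in H^q(Z_k(M);\Z_2)$.

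\begin{definition}[\cite{Guth09,LMN}]
A \emph{$p$-sweep-out} is a continuous map $\Phi$ from a finite complex to $Z_k(M)$ with $\Phi^*\lambda^p\neq0$ and no concentration of mass. The latter means that the mass of $\Phi(x)$ in balls of radius $r$ tends to $0$ uniformly as $r\to0$. The number $\omega^k_p(M)$ is the infimum, over all $p$-sweep-outs, of the supremum of the mass of $\Phi(x)$.
\end{definition}

Suppose $F:M\to\R^q$ is PL and its fibers have finite $k$-volume. Then $F$ has rank $q$ on each $n$-simplex. A generic fiber $F^{-1}(y)$ is a cycle $z(y)$, and for a generic segment the chain $F^{-1}([y,y'])$ has boundary $z(y)+z(y')$ and volume at most $C_F|y-y'|$. Hence $z$ extends to a continuous map
\begin{equation}\label{fibers}
z:S^q=\R^q\cup\{\infty\}\to Z_k(M),\qquad \operatorname{spt}z(y)\subset F^{-1}(y),\quad z(\infty)=0.
\end{equation}
Preimages of simplices serve as Almgren's fillings and add up to $[M]$. So $z^*\lambda\neq0$, and $\omega_1^k(M)\leq\W_k(M)$.

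\begin{notation}
In Sections \ref{sec:iso}--\ref{sec:spectrum} we fix $p\geq 1$ and write the metric of $M$ as $g=\phi^2g_0$, where $\Ricci(g_0)\geq-(n-1)$ and $V_0=\Vol(M,g_0)\leq\MCV(M)+1$. Distances, the closed balls $B(x,r)$ and the volume element $dV^0$ refer to $g_0$, while $\Vol$ and $\Vol_k$ refer to $g$. The letter $C$ denotes constants depending only on $n$. We scale $g$ so that
\[\Vol(M)=\Lambda:=p+V_0.\]
It suffices to prove $\W_k(M)\leq C\Lambda$ (and take $p=1$) and $\omega_p^k(M)\leq C\Lambda$.
\end{notation}

Curvature enters only through two consequences of the Bishop--Gromov inequality, valid for $r\leq R\leq100$. A ball of radius $r$ has $g_0$-volume at most $Cr^n$, and an $r$-separated subset of a ball of radius $R$ has at most $C(R/r)^n$ points.

For every sufficiently small $\delta$, the manifold $(M,g_0)$ has a smooth triangulation whose $n$-simplices have diameter at most $\delta$ and are parametrized by $C$-bilipschitz maps of the regular simplex of edge $\delta$; see \cite{BDG,Bow}. We take $\delta$ to be a power of $1/2$ so small that $\phi$ varies by a factor of at most $2$ on each simplex. We also take it smaller than all the radii in Lemma \ref{cover}, which does not involve the triangulation.

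Let $\cV$ be the set of vertices and $\cT$ the set of closed $n$-simplices. By comparing volumes, a ball of radius $4\delta$ meets at most $C$ simplices. Put
\[m(\Delta)=\int_\Delta\phi^k\,dV^0\qquad(\Delta\in\cT).\]
For every $k$-plane $P$ in the affine structure of $\Delta$ we have
\begin{equation}\label{plane}
\Vol_k(P\cap\Delta)\leq C\delta^{-q}m(\Delta).
\end{equation}
For $E\subset\cV$, let $[E]\subset\cT$ consist of the simplices with all vertices in $E$. Let $\partial E\subset\cT$ consist of those with a vertex in $E$ and a vertex outside $E$.

\section{Isoperimetric inequality}\label{sec:iso}

Choose a vertex $x_\Delta$ of each $\Delta\in\cT$. A \emph{weight} is a function $w:\cT\to[0,\infty)$. We regard it as a measure on $\cT$, and also as a measure on $M$ by placing the mass $w(\Delta)$ at $x_\Delta$. Its restriction to $\cS\subset\cT$ is written $w_\cS$.

For each $r\in\{\delta,2\delta,4\delta,\dots,1\}$ fix a maximal $r$-separated set $N_r\subset M$. Sums over $r$ run over these scales. Put $s=n+1$ and define
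\[\|w\|_0=w(M),\qquad
\|w\|_j=\Big(\sum_r\sum_{x\in N_r}\big(r^{-j}w(B(x,r))\big)^s\Big)^{1/s}\quad(1\leq j\leq q).\]
These norms are monotone and subadditive in $w$. The index $j$ will be the number of cuts that remain to be made. We abbreviate $\|m_\cS\|_j$ to $\|\cS\|_j$.

For $j\geq1$ and $\delta\leq R\leq1$, the packing bound gives the following.
\begin{enumerate}
\item[(N1)] $w(B(x,3R))\leq CR^j\|w\|_j$ for every $x\in M$.
\item[(N2)] $\sum_{x\in N_r}w(B(x,4r))^s\leq C\sum_{x\in N_r}w(B(x,r))^s$ for every scale $r$.
\item[(N3)] If $w$ is supported in a ball of radius $3R$, the scales $r\geq R/6$ contribute at most $(CR^{-j}w(M))^s$ to $\|w\|_j^s$.
\end{enumerate}
For (N3), note that each such scale has at most $C$ non-zero terms, and sum a geometric series.

\begin{lemma}\label{initial}
If the union $\Omega$ of the simplices in $\cS$ has $\Vol(\Omega)\leq1$, then $\|\cS\|_q\leq C$.
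\end{lemma}

\begin{proof}
Let $u=\phi^k1_\Omega$, so that $\int u^{n/k}dV^0\leq1$. For $x\in N_r$ put
\[c(x,r)=r^{-q}\int_{B(x,2r)}u\,dV^0\ \geq\ r^{-q}m_\cS(B(x,r)).\]
H\"older's inequality gives $c(x,r)\leq C$. Let $t>0$. For a small $\epsilon=\epsilon(n)$, the set $\{u\leq\epsilon tr^{-k}\}$ contributes at most $t/2$ to $c(x,r)$. The balls $B(x,2r)$, $x\in N_r$, have bounded overlap, so
\[\#\{(x,r):c(x,r)>t\}\leq\frac Ct\sum_r r^{-q}\int_{\{u>\epsilon tr^{-k}\}}u\,dV^0
\leq\frac Ct\int u\Big(\frac ut\Big)^{q/k}dV^0\leq Ct^{-n/k}.\]
Since $s>n/k$, it follows that $\sum c(x,r)^s\leq C$.
\end{proof}

\begin{proposition}\label{cut}
Let $w$ be a weight, $x\in M$ and $\delta\leq R\leq1$. Let $E$ minimize $w(\partial E)$ among the vertex sets with $\cV\cap B(x,R)\subset E\subset B(x,2R)$. Then
\begin{enumerate}
\item $w(\partial E)\leq\frac\delta R\,w(B(x,3R))$;
\item $\|w_{\partial E}\|_{j-1}\leq C\delta\|w\|_j$ for $1\leq j\leq q$.
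\end{enumerate}
\end{proposition}

\begin{proof}
Write $D(z,t)=\cV\cap B(z,t)$. For fixed $z$, a given simplex belongs to $\partial D(z,t)$ only for $t$ in an interval of length at most $\delta$. Averaging over the competitors $D(x,t)$, $R\leq t\leq2R$, proves (1). By (N1),
\begin{equation}\label{total}
w(\partial E)\leq C\delta R^{j-1}\|w\|_j,
\end{equation}
which is (2) for $j=1$.

Let $j\geq2$. By \eqref{total} and (N3), the scales $r\geq R/6$ contribute at most $(C\delta\|w\|_j)^s$ to $\|w_{\partial E}\|_{j-1}^s$. Now let $r<R/6$ and $z\in N_r$. Averaging over $2r\leq t\leq3r$ gives a set $D=D(z,t)$ with $w(\partial D)\leq\frac\delta rw(B(z,4r))$. Its diameter is less than $R$, so it lies in $B(x,2R)$ or misses $B(x,R)$. Thus $E\cup D$ or $E\setminus D$ is a competitor. The boundary of either set is contained in $\partial D\cup(\partial E\setminus[D])$, so minimality gives $w(\partial E\cap[D])\leq w(\partial D)$. Every simplex with $x_\Delta\in B(z,r)$ belongs to $[D]$. Therefore
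\[r^{-(j-1)}w_{\partial E}(B(z,r))\leq\delta\,r^{-j}w(B(z,4r)).\]
Take $s$-th powers, sum over $z$ and $r$, and apply (N2).
\end{proof}

\section{The width of small subsets}\label{sec:small}

The discrete form of a sweep-out is a linear order on the vertices. Its slices are the boundaries of the initial segments.

\begin{proposition}\label{order}
Let $w$ be a weight, let $1\leq j\leq q$, and let $U\subset\cV$ lie in a ball of radius $1$. There is a linear order on $U$ such that every initial segment $I$ satisfies
\[\|w_{[U]\cap\partial I}\|_{j-1}\leq C\delta\|w\|_j.\]
\end{proposition}

\begin{proof}
Define an auxiliary weight $\mu$ by
\[\mu(\cS)=\sum_r\sum_{x\in N_r}r^{-js}\,w(B(x,r))^{s-1}\,w_\cS(B(x,r)).\]
Then $\|w_\cS\|_j^s\leq\mu(\cS)$, with equality for $\cS=\cT$. We prove the bound $C'\delta\mu([U])^{1/s}$ by induction on $\mu([U])$, which takes finitely many values. If $\mu([U])=0$, any order will do.

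Otherwise let $R\in\{\delta,2\delta,\dots,1\}$ be the least scale for which some ball $B(x,R)$ carries more than half of $\mu_{[U]}$. We choose at most $C$ vertex sets $E_1,E_2,\dots$ covering $\cV\cap B(x,R)$ such that
\begin{equation}\label{halves}
\mu([U\cap E_a])\leq\tfrac12\mu([U]),\qquad
\|w_{[U]\cap\partial E_a}\|_{j-1}\leq C\delta\mu([U])^{1/s}.
\end{equation}
If $R\geq4\delta$, cover $B(x,R)$ by at most $C$ balls of radius $R/4$ and apply Proposition \ref{cut} to each of them with the weight $w_{[U]}$. Each $E_a$ lies in a ball of radius $R/2$, so the first inequality follows from the choice of $R$. If $R<4\delta$, let the $E_a$ be the single vertices of $B(x,R)$. Then $[E_a]$ is empty and $\partial E_a$ has at most $C$ elements. Each $\Delta\in[U]$ satisfies $\|w_{\{\Delta\}}\|_{j-1}\leq C\delta^{1-j}w(\Delta)\leq C\delta\|w_{[U]}\|_j$, so \eqref{halves} holds in this case too.

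Partition $U$ into the sets $U_a=(U\cap E_a)\setminus\bigcup_{b<a}E_b$ and the remainder $U_0$. The remainder misses $B(x,R)$, so $\mu([U_a])\leq\frac12\mu([U])$ for all $a\geq0$. Order each piece by induction and concatenate the orders.

An initial segment $I$ splits at most one piece $U_b$. A simplex of $[U]$ with vertices in two different pieces belongs to some $\partial E_a$. Hence
\[[U]\cap\partial I\subset\big([U_b]\cap\partial(I\cap U_b)\big)\cup\bigcup_a\big([U]\cap\partial E_a\big).\]
The corresponding norm is at most $(2^{-1/s}C'+C)\delta\mu([U])^{1/s}$. Taking $C'=C/(1-2^{-1/s})$ closes the induction.
\end{proof}

Next we cover $M$ by balls of $g$-volume at most one. Their number cannot be bounded in terms of $\Lambda$, since $g_0$ may be collapsed and $g$ may have long conformal necks. We order the balls so that the necks are traversed one at a time. Call $i$ and $l$ \emph{neighbours}, and write $i\sim l$, if $4B_i\cap4B_l\neq\emptyset$. In particular $i\sim i$.

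\begin{lemma}\label{cover}
There are a finite sequence of balls $B_i=B(x_i,R_i)$ covering $M$, with $R_i\leq1/100$, and a set $J$ of indices such that:
\begin{enumerate}
\item $\Vol(4B_i)\leq1$;
\item each $i$ has at most $C$ neighbours $l$, and they satisfy $R_l\leq1.1R_i$;
\item at most $C\Lambda$ indices $i\in J$ have $R_i<1/200$;
\item for each $i$, the set $A(i)=\{l\leq i:\ l\sim l'\text{ for some }l'\geq i\}$ has at most $C$ elements outside $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\rho(x)=\sup\{r\leq1:\Vol(B(x,r))\leq1\}$ is positive and $1$-Lipschitz. Take a maximal disjoint family of balls $B(x_i,\rho(x_i)/300)$, and put $\rho_i=\rho(x_i)$ and $R_i=\rho_i/100$. By the Lipschitz property, the $B_i$ cover $M$ and neighbours satisfy $R_l\leq1.1R_i$. Property (1) is immediate, and packing gives (2).

Go through the balls $B(x_i,\rho_i)$ with $\rho_i<1$ in order of increasing radius, keeping each one that is disjoint from those already kept. Each has $g$-volume at least $1$, so the set $P$ of centers kept has at most $\Lambda$ points. Every $x_i$ with $\rho_i<1$ is within $2\rho_i$ of $P$.

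Enumerate $P=\{z_1,z_2,\dots\}$ so that each $z_a$ is a point of $P$ farthest from $\{z_1,\dots,z_{a-1}\}$. Call this distance $d_a$, with $d_1=\infty$. The $d_a$ are non-increasing, and for any $r>0$ every point of $P$ is within $r$ of some $z_a$ with $d_a\geq r$.

If $\rho_i=1$, give $i$ the label $a(i)=0$. Otherwise let $a(i)$ be the least $a$ with $\dist(x_i,z_a)\leq3\rho_i$. Taking $r=\rho_i$ above shows that $d_{a(i)}\geq\rho_i$. Let $J$ consist of the indices that have $\rho_i\geq1/2$ or have a neighbour with a different label. Renumber the balls so that the pairs $(a(i),\rho_i)$ are lexicographically non-decreasing.

Suppose $i\sim l$ and $0<a(l)<a(i)=a$. Then
\[\rho_i\leq d_a\leq\dist(z_a,z_{a(l)})\leq3\rho_i+\dist(x_i,x_l)+3\rho_l\leq7\rho_i.\]
So $\rho_i$ is comparable to $d_a$ and $x_i\in B(z_a,3d_a)$. By packing, there are at most $C$ such $i$ for each $a$. Every index of $J$ with $\rho<1/2$ is a neighbour of such an $i$, because none of its neighbours has label $0$. This proves (3).

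Finally let $l\in A(i)\setminus J$, with $l\sim l'\geq i$. Then $a(l)=a(l')>0$, so $a(i)$ has the same value and $\rho_l\leq\rho_i\leq\rho_{l'}\leq1.1\rho_l$. Also $x_l\in B(z_{a(i)},3\rho_i)$. Packing gives (4).
\end{proof}

\section{Proof of the width inequality}\label{sec:proof}

We first construct a fixed set of simplices that will contain most of every fiber. Let $\cT_i=\{\Delta:x_\Delta\in3B_i\}$. These simplices lie in $4B_i$, so $\|\cT_i\|_q\leq C$ by Lemma \ref{initial}.

For $\cS\subset\cT$, let $E_i(\cS)$ be a minimizer as in Proposition \ref{cut} for the ball $B_i$ and the weight $m_{\cS\cap\cT_i}$. We choose it to depend only on $i$ and $\cS\cap\cT_i$. Note that $\partial E_i(\cS)\subset\cT_i$. Define
\[\cK_0=\cT,\qquad\cK_{j+1}=\bigcup_i\big(\cK_j\cap\partial E_i(\cK_j)\big),\qquad
\cK_{j+1}^*=\bigcup_{i\in J}(\cK_{j+1}\cap\cT_i)\]
for $0\leq j<q$, and put $\cK_0^*=\cT$.

\begin{lemma}\label{skeleton}
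For all $i$ and $0\leq j\leq q$ we have $\|\cK_j\cap\cT_i\|_{q-j}\leq C\delta^j$. Moreover $m(\cK_q^*)\leq C\delta^q\Lambda$.
\end{lemma}

\begin{proof}
The set $\cK_{j+1}\cap\cT_i$ is covered by the sets $\cK_j\cap\partial E_l(\cK_j)$ with $l\sim i$. So the first claim follows by induction from Proposition \ref{cut}(2). With Lemma \ref{cover}(3), it shows that the indices $i\in J$ with $R_i<1/200$ contribute at most $C\delta^q\Lambda$ to $m(\cK_q^*)$.

Proposition \ref{cut}(1) gives
\[m(\cK_{j+1}\cap\cT_i)\leq\frac{C\delta}{R_i}\sum_{l\sim i}m(\cK_j\cap\cT_l).\]
Iterate this $q$ times and sum over the indices with $R_i\geq1/200$. By Lemma \ref{cover}(2) their total contribution is at most $C\delta^qm(M)$. Finally, $m(M)\leq\Lambda^{k/n}V_0^{q/n}\leq\Lambda$ by H\"older's inequality.
\end{proof}

Call $\cR\subset\cT$ \emph{$j$-small} if it is covered by at most $C_j$ of the sets $\cT_i$ and $\|\cR\|_{q-j}\leq C_j\delta^j$. Here $C_0=1$, and the next lemma determines $C_{j+1}$ from $C_j$ and $n$. Functions on $\cV$ are extended affinely over the simplices.

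\begin{lemma}\label{step}
Let $0\leq j<q$, let $\cR$ be $j$-small, and put $\cS=\cK_j\cup\cR$. There is a linear order on $\cV$ such that, for every strictly increasing $h:\cV\to\R$ and every $t\in\R$,
\[\{\Delta\in\cS:t\in h(\Delta)\}\subset\cK_{j+1}^*\cup\cR'\]
for some $\cR'$ which is covered by at most $C_{j+1}/n$ of the $\cT_i$ and has $\|\cR'\|_{q-j-1}\leq C_{j+1}\delta^{j+1}/n$.
\end{lemma}

\begin{proof}
By Lemma \ref{skeleton}, $\|\cS\cap\cT_i\|_{q-j}\leq C\delta^j$ for every $i$. Put $E_i=E_i(\cS)$ and $U_i=E_i\setminus\bigcup_{l<i}E_l$. The $U_i$ partition $\cV$, and $[U_i]\subset\cT_i$. Order $U_i$ by Proposition \ref{order}, with the weight $m_{\cS\cap\cT_i}$ and the index $q-j$. Concatenate these orders.

Let $I$ be an initial segment whose last element is in $U_i$. We claim that
\begin{equation}\label{slice}
\partial I\subset\big([U_i]\cap\partial(I\cap U_i)\big)\cup\bigcup_{l\in A(i)}\partial E_l.
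\end{equation}
Let $\Delta\in\partial I$, and let $U_l$ and $U_{l'}$ be the first and last pieces containing a vertex of $\Delta$. Then $l\leq i\leq l'$. If $l=l'$, then $\Delta$ belongs to the first term. If $l<l'$, then $\Delta\in\partial E_l$ and $l\sim l'$. This proves the claim.

If $l\in J$ and $\cT_l\cap\cR=\emptyset$, then $E_l=E_l(\cK_j)$ and $\cS\cap\partial E_l\subset\cK_{j+1}^*$. By Lemma \ref{cover}(2),(4), this accounts for all but $C$ of the terms in \eqref{slice}. Each remaining term lies in a single $\cT_l$. Its intersection with $\cS$ has $\|\cdot\|_{q-j-1}\leq C\delta^{j+1}$, by Proposition \ref{cut} or Proposition \ref{order}.

Finally, a simplex with $t\in h(\Delta)$ belongs to $\partial I$ for one of the two initial segments $\{h<t\}$ and $\{h\leq t\}$. So the lemma holds for a sufficiently large $C_{j+1}$.
\end{proof}

\begin{proposition}\label{map}
For $0\leq j\leq q$ there are a PL map $F_j:M\to\R^j$ and finite families $H_1,\dots,H_j$ of functions on $\cV$, all of whose values are jointly algebraically independent over $\Q$, such that for every $y\in\R^j$:
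\begin{enumerate}
\item the set $\cS_y=\{\Delta\in\cT:y\in F_j(\Delta)\}$ lies in $\cK_j^*\cup\cR_y$ for some $j$-small $\cR_y$;
\item $F_j^{-1}(y)$ is covered by at most $j!$ fibers of maps $(h_1,\dots,h_j)$ with $h_i\in H_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The case $j=0$ is trivial. Suppose $F_j$ has been constructed, with $j<q$. Each $y\in\R^j$ has an open neighbourhood $O_y$ in which $\cS_{y'}\subset\cS_y$, namely the complement of the compact sets $F_j(\Delta)$, $\Delta\notin\cS_y$. Triangulate a cube containing $F_j(M)$ so finely that the star of each vertex $\alpha$ lies in some $O_{y_\alpha}$. Let $\psi_\alpha$ be the barycentric coordinate of $\alpha$.

Choose $h_\alpha:\cV\to(0,1)$ strictly increasing for the order that Lemma \ref{step} assigns to $\cR_{y_\alpha}$. This is an open condition, so algebraic independence can be maintained. Put $H_{j+1}=\{h_\alpha\}$ and
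\[f(x)=\max_\alpha\big(h_\alpha(x)+(j+1)\psi_\alpha(F_j(x))\big),\qquad F_{j+1}=(F_j,f).\]
This map is affine on the simplices of a subdivision of our triangulation of $M$.

At each point $y$ of the cube, at most $j+1$ of the $\psi_\alpha(y)$ are positive, and one of them is at least $1/(j+1)$. On $F_j^{-1}(y)$ the maximum is therefore attained only by indices with $\psi_\alpha(y)>0$. Hence
\[F_{j+1}^{-1}(y,t)\subset\bigcup_{\alpha:\ \psi_\alpha(y)>0}F_j^{-1}(y)\cap h_\alpha^{-1}\big(t-(j+1)\psi_\alpha(y)\big).\]
This gives (2). For each $\alpha$ in the union we have $\cS_y\subset\cS_{y_\alpha}\subset\cK_j\cup\cR_{y_\alpha}$. Applying Lemma \ref{step} to these at most $n$ indices gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F=F_q$. By algebraic independence, each map $(h_1,\dots,h_q)$ has rank $q$ on each $\Delta\in\cT$. So $F^{-1}(y)\cap\Delta$ lies in at most $q!$ planes of dimension $k$. By \eqref{plane} and Lemma \ref{skeleton},
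\[\Vol_k(F^{-1}(y))\leq C\delta^{-q}m(\cS_y)\leq C\delta^{-q}\big(m(\cK_q^*)+m(\cR_y)\big)\leq C\Lambda.\qedhere\]
\end{proof}

\section{Volumes of parametric sweep-outs}\label{sec:spectrum}

In this section we prove Theorem \ref{spectrum}. Keep $F=F_q$. Since the set $\cK_q^*$ is common to all fibers, any $p$ points $y_1,\dots,y_p$ satisfy
\begin{equation}\label{union}
m(\cS_{y_1}\cup\dots\cup\cS_{y_p})\leq C\delta^q(\Lambda+p)\leq C\delta^q\Lambda.
\end{equation}
We push the fibers into the $k$-skeleton, where their overlaps cancel mod $2$.

\begin{lemma}\label{bend}
There is a Lipschitz map $\beta:M\to M$, homotopic to the identity, such that $\Vol_k(\beta(F^{-1}(Y)))\leq C\Lambda$ for every set $Y\subset\R^q$ of at most $p$ points. Moreover, each $\beta(F^{-1}(y)\cap\Delta)$ lies in at most $C$ $k$-planes of $\Delta$.
\end{lemma}

\begin{proof}
Let $t_v$, $v\in\cV$, be the barycentric coordinates on $M$, and let $t_{(1)}\geq t_{(2)}\geq\dots$ be their decreasing rearrangement. Put $L_\epsilon=\{t_{(1)}-t_{(k+2)}\leq\epsilon\}$. In each simplex, $L_0$ is a rational polyhedron of dimension $q-1$.

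Let $G=(h_1,\dots,h_q)$ with $h_i\in H_i$, and let $\Delta_0,\dots,\Delta_q\in\cT$ be pairwise disjoint. We claim that
\[\bigcap_{i=0}^qG(L_0\cap\Delta_i)=\emptyset.\]
By varying the vertex values of $G$ we can translate these $q+1$ polyhedra independently. They have dimension less than $q$, so almost all such translates have no common point. The vertex values for which the claim fails thus form a null set. This set is semialgebraic over $\Q$, so it lies in the zero set of a non-zero rational polynomial. The claim now follows from algebraic independence.

By compactness there is $0<\epsilon<1/(n+1)$ for which the claim holds with $L_\epsilon$ in place of $L_0$, for all the finitely many choices of $G$ and $\Delta_i$. Each simplex meets at most $C$ others. So by Proposition \ref{map}(2), a fiber of $F$ meets $L_\epsilon\cap\Delta$ for at most $C$ simplices $\Delta$.

Put $\tau=\min\{t_{(k+2)},\,t_{(1)}-\epsilon\}\geq0$. Let $\beta(x)$ be the point with barycentric coordinates proportional to $\max\{t_v(x)-\tau(x),0\}$. The sum of these numbers is at least $\epsilon$, so $\beta$ is Lipschitz. It maps each simplex to itself, hence is homotopic to the identity, and it maps $M\setminus L_\epsilon$ into the $k$-skeleton. Each simplex splits into at most $C$ convex pieces on which $\beta$ is projective. This gives the second assertion.

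By \eqref{plane} and \eqref{union}, the set $\beta(F^{-1}(Y)\setminus L_\epsilon)$ has volume at most $C\Lambda$. The rest of the image lies in at most $Cp$ plane sections of simplices. A section of $\Delta\in\cT_i$ has volume at most $C\delta^{-q}m(\Delta)\leq C\|\cT_i\|_q\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Let $Z(y)=\beta_\#z(y)$, with $z$ as in \eqref{fibers}. Then $Z^*\lambda\neq0$. The mass of a mod $2$ cycle of finite mass is at most the Hausdorff measure of its support. By Lemma \ref{bend}, sums of at most $p$ cycles $Z(y)$ have mass at most $C\Lambda$ and no concentration of mass. It remains to arrange such sums into a family detecting $\lambda^p$. This is classical (compare \cite{Guth09}), and we recall the argument.

If $q=1$, let $X=\mathbb{RP}^p$ parametrize the non-zero polynomials of degree at most $p$ up to scale. Let $\Phi$ be the sum of $Z(y)$ over the real roots $y$, counted with multiplicity. The class $\Phi^*\lambda$ is non-zero on the line of polynomials of degree at most one, so its $p$-th power is non-zero.

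If $q\geq2$, let $X$ be the $p$-th symmetric product of $S^q$, and put $\Phi(y_1+\dots+y_p)=\sum Z(y_i)$. Choose distinct points $a_1,\dots,a_p\in S^q$, and let $D_i\subset X$ consist of the configurations containing $a_i$. Since $X\setminus D_i$ is contractible, $\Phi^*\lambda$ lifts to a class $\alpha_i\in H^q(X,X\setminus D_i;\Z_2)$.

The $D_i$ have the single common point $o=a_1+\dots+a_p$. Near $o$, the space $X$ is a product of $p$ discs and $D_i=\{y_i=a_i\}$. The sphere $\{y+\sum_{l\neq i}a_l\}$ meets $D_i$ only at $o$, and $\Phi^*\lambda$ is non-zero on it. So near $o$ the class $\alpha_i$ is the orientation class of the $i$-th disc, and $\alpha_1\cdots\alpha_p$ generates $H^{pq}(X,X\setminus\{o\};\Z_2)$. The singular set of $X$ has codimension at least two, so $X$ has a mod $2$ fundamental class. On that class $\Phi^*\lambda^p$ takes the value $1$.
\end{proof}

\section{Manifolds of large width}\label{sec:sharp}

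In this section we prove Theorem \ref{sharp}. We write $d$ for the coboundary and $|b|$ for the number of cells in the support of a cochain $b$. We use the following known result.

\begin{theorem}[\cite{LSV,BoS,KM}]\label{expanders}
For every $q\geq1$ there are a contractible simplicial complex $\cB$ with $H_c^j(\cB;\Q)=0$ for $j<q$, a group $\Gamma$ acting freely and cocompactly on $\cB$, and subgroups $\Gamma_i$ of finite index $\kappa_i\to\infty$ with the following property. Let $K_i$ be the $q$-skeleton of $\Gamma_i\backslash\cB$. For every prime $\ell$ there is $\eta>0$ such that, for all $i$ and $0\leq j<q$, with coefficients in $\Z/\ell$:
\begin{enumerate}
\item every coboundary $b\in C^{j+1}(K_i)$ equals $da$ for some $a$ with $|a|\leq|b|/\eta$;
\item every cocycle $b\in C^j(K_i)$ with $|b|<\eta\kappa_i$ is a coboundary.
\end{enumerate}
\end{theorem}

Here $\cB$ is a sufficiently thick Bruhat--Tits building of type $\widetilde A$ and of sufficiently large dimension. The quotients form a congruence tower of the Ramanujan complexes of Lubotzky, Samuels and Vishne \cite{LSV}. The vanishing of $H_c^j$ below the top dimension is due to Borel and Serre \cite{BoS}. Properties (1) and (2) constitute cosystolic expansion. They were proved for $\ell=2$ in \cite{EK}, and for all abelian coefficient groups on the same complexes by Kaufman and Mass \cite[Corollary 1.9]{KM}; see also \cite{DD}.

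Let $\widetilde K$ be the $q$-skeleton of $\cB$. The next proposition places $\widetilde K$, at the level of chains, in a manifold with only one more dimension.

\begin{proposition}\label{section}
There are a closed oriented smooth $(q+1)$-manifold $Y$, a connected regular cover $\widehat Y\to Y$ with deck group $\Gamma$, an integer $D\neq0$, and an equivariant chain map
\[\sigma:C_*(\widetilde K;\Z)\to C_*(\widehat Y;\Z)\]
which sends each vertex to a $0$-chain with coefficient sum $D$.
\end{proposition}

\begin{proof}
We work over $\Q$ and clear denominators at the end, which is possible because $\widetilde K$ has finitely many orbits of cells.

The complex $C_c^*(\widetilde K)$ has cohomology only in degree $q$. Let $A=H_c^q(\widetilde K)$, a $\Q\Gamma$-module. For any free $\Gamma$-CW complex $E$ we have
\[\Hom_\Gamma(C_*(\widetilde K),C_*(E))=C_*(E)\otimes_\Gamma C_c^*(\widetilde K).\]
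Since $C_*(E)$ is free, we may replace $C_c^*(\widetilde K)$ by $A$ when computing homology. So homotopy classes of equivariant chain maps $C_*(\widetilde K)\to C_*(E)$ correspond, naturally in $E$, to elements of $H_q(\Gamma\backslash E;A)$. Let $\zeta\in H_q(\Gamma;A)$ correspond to the inclusion $\widetilde K\subset\cB$. It suffices to find $Y$ and a surjection $\pi_1Y\to\Gamma$ such that $\zeta$ lies in the image of $H_q(Y;A)$. The corresponding chain map then preserves the augmentation, because the inclusion does.

Let $\Pi=A\rtimes\Gamma$, with projection $\pi:\Pi\to\Gamma$. The Hochschild--Serre spectral sequence for $H_*(\Pi;\Q)$ has $E^2_{i,j}=H_i(\Gamma;\bigwedge^jA)$. The automorphism $(v,\gamma)\mapsto(2v,\gamma)$ acts on the $j$-th row by $2^j$, so all differentials from $E^2$ on vanish. Hence $\zeta\in E^2_{q,1}$ is represented by a class $u\in H_{q+1}(\Pi;\Q)$ of filtration $q$.

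The crossed homomorphism $(v,\gamma)\mapsto v$ defines a class $\xi\in H^1(\Pi;A)$ whose restriction to $A$ is the identity. Cap product with $\xi$ respects the filtration, and on the fiber it is the identity map $H_1(A;\Q)\to A$. Therefore $\pi_*(u\cap\xi)=\pm\zeta$.

By Thom's theorem \cite{Thom}, a non-zero multiple of $u$ equals $f_*[Y]$ for a map $f:Y\to B\Pi$ from a closed oriented manifold. Taking connected sums of the components and of copies of $S^1\times S^q$, we may assume that $Y$ is connected and that $\pi_1Y\to\Gamma$ is onto. The class $[Y]\cap f^*\xi\in H_q(Y;A)$ then maps to a non-zero multiple of $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $M=Y$ if $k=1$ and $M=Y\times S^{k-1}$ otherwise, with any metric. Let $M_i$ be the cover corresponding to $\Gamma_i$, and fix a prime $\ell$ not dividing $D$. In this proof constants may depend on everything except $i$ and the map $F$ below.

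Fix a smooth triangulation of $M$ and lift it to the covers. By cellular approximation, we may regard $\sigma$ as taking values in the chains of the dual cell structure on the $\Gamma$-cover of $M$. By equivariance it induces cochain maps
\[\sigma^*:C^*(M_i;\Z/\ell)\to C^*(K_i;\Z/\ell),\qquad|\sigma^*b|\leq C|b|,\qquad\sigma^*1=D.\]

Let $F:M_i\to\R^q$ be a PL map with fibers of volume at most $W$. Triangulate $S^q$ finely and in general position with respect to $F$. The oriented preimages $T(\tau)=F^{-1}(\tau)$ of its simplices are integral chains of mass at most $W$, since for $\dim\tau>0$ their masses tend to zero with the mesh. They satisfy $\partial T(\tau)=T(\partial\tau)$ and $T([S^q])=[M_i]$.

We use the Federer--Fleming deformation theorem in the following form \cite[\S10.3]{ECH}. An integral Lipschitz chain $S$ with simplicial boundary can be written as $P+\partial Q$, where $P$ is simplicial and the masses of $P$ and $Q$ are at most $C$ times that of $S$. The constant is the same in all the covers. Applying this to $T(\tau)-Q(\partial\tau)$, by induction on $\dim\tau$, we get
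\[T(\tau)-Q(\partial\tau)=P(\tau)+\partial Q(\tau),\qquad\partial P(\tau)=P(\partial\tau),\]
with all masses at most $CW$ and $P([S^q])=[M_i]$.

By Poincar\'e duality, $P(\tau)$ is a cochain of degree $q-\dim\tau$ on the dual cells. Reduce it mod $\ell$ and apply $\sigma^*$. After adjusting signs we obtain cochains $b(\tau)$ on $K_i$ with
\[db(\tau)=b(\partial\tau),\qquad|b(\tau)|\leq CW,\qquad b([S^q])=\pm D\neq0.\]
For a vertex $v$ the cycle $T(v)$ is null-homologous, so $b(v)$ is a coboundary.

Suppose $W<c\kappa_i$ with $c$ small. By induction on $j=\dim\tau<q$, we construct cochains $H(\tau)$ of degree $q-j-1$ with
\[dH(\tau)=b(\tau)-H(\partial\tau),\qquad|H(\tau)|\leq CW.\]
At each stage the right-hand side of the equation is a cocycle of size at most $CW<\eta\kappa_i$. It is a coboundary, as noted above if $j=0$ and by Theorem \ref{expanders}(2) if $j>0$. So Theorem \ref{expanders}(1) provides $H(\tau)$.

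For $j=q$ the cocycle $b(\tau)-H(\partial\tau)$ has degree $0$, and Theorem \ref{expanders}(2) says that it vanishes. Summing over the $q$-simplices gives $b([S^q])=H(\partial[S^q])=0$, a contradiction. Thus $W\geq c\kappa_i$, and $\kappa_i=\Vol(M_i)/\Vol(M)$.

Now let $k\geq n/2$, so that $n+1\geq2q+1$. Embed $K=\Gamma\backslash\widetilde K$ in $\R^{n+1}$, and take for $M$ the boundary of a smooth regular neighbourhood. By general position, $K$ can be pushed off itself inside the neighbourhood and then into $M$. So the projection $M\to K$ has a section up to homotopy. This gives $\sigma$ with $D=1$, and we may take $\ell=2$. Given a $1$-sweep-out $\Phi$ with masses at most $W$, choose a $q$-cycle in its domain on which $\Phi^*\lambda$ is non-zero. The argument above applies mod $2$, with this cycle in place of $[S^q]$ and Almgren's small fillings in place of the preimages $T(\tau)$. Hence $\omega_1^k(M_i)\geq c\kappa_i$.
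\end{proof}

\end{document}
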